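\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ot}{\otimes}
\newcommand{\act}{\triangleright}
\newcommand{\eps}{\varepsilon}
\newcommand{\dem}{\noindent{\em Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\title{\bf On the quantization of Manin triples attached to real forms:
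locally compact quantum groups for $\mathfrak{sl}(n,\R)$,
$\mathfrak{sl}(n,\HH)$, $\mathfrak{so}(n,1)$ and $\mathfrak{e}_{6(-26)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\noindent{\bf Abstract}\\
A real form $\g_0$ of a complex simple Lie algebra is one half of a Manin
triple, and this triple is quantized by a Hopf $*$-algebra $U_q(\g_0)$.
We integrate $U_q(\g_0)$, for every $0<q<1$, to a locally compact quantum
group when $\g_0$ is $\mathfrak{sl}(n,\R)$, $\mathfrak{sl}(n,\HH)$,
$\mathfrak{so}(n,1)$ ($n\neq3$) or $\mathfrak{e}_{6(-26)}$. Among noncompact
real forms, this seems to have been known only for $\mathfrak{sl}(2,\R)$.
We first show that the corresponding compact quantum symmetric space, crossed
by a torus, is a type I factor. This yields a unitary $2$-cocycle, and we
identify the twisted quantum group through its invariant differential operators.

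\section{Introduction}

Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\jj$, simple
roots $\alpha_i$ ($i\in I$), Cartan matrix $(a_{ij})$, root lattice $\Lambda$
and Weyl group $W$. Let $\mathfrak n$ be the sum of the positive root spaces.
We normalize the scalar product by $(\alpha_i,\alpha_i)=2d_i$, where the $d_i$
are coprime positive integers.

A {\bf Vogan diagram} is an involution $\tau$ of the Dynkin diagram, possibly
trivial, together with signs $\eps_i$ such that $\eps_i=1$ when $\tau i\neq i$.
It defines an involution $\theta$ of $\g$, which sends the Chevalley generators
of index $i$ to $\eps_i$ times those of index $\tau i$. Let $\g_0$ be the real
form with Cartan involution $\theta$ and fundamental Cartan subalgebra
$\jj\cap\g_0$. It is Lagrangian for the imaginary part of the Killing form. If
$\mathfrak c$ is a Lagrangian complement of $\jj\cap\g_0$ in $\jj$, then $\g_0$
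and $\mathfrak n\oplus\mathfrak c$ form a {\bf Manin triple} in $\g$ (see [D1],
[D2] for the general theory). Hence $\g_0$ is the Lie algebra of a Poisson--Lie
group, and one asks for a quantum group with this classical limit.

The algebraic answer is known ([Tw], [Re]). Fix $0<q<1$ and put $q_i=q^{d_i}$.
Choose a set $I_1$ of representatives of the two-element orbits of $\tau$. Let
$\sigma$ be the projection of $\Lambda$ onto $\Lambda^-:=(1-\tau)\Lambda$ given by
$$\sigma\alpha_i=\alpha_i-\tau\alpha_i\quad(i\in I_1),\qquad
\sigma\alpha_i=0\quad(i\notin I_1),$$
and let $\sigma^t$ be its transpose. Put $\gamma_i=(1+\sigma-\sigma^t)\alpha_i$,
and let $\Gamma$ be the lattice generated by the $\gamma_i$ and $\tau\gamma_i$.
It contains $2\alpha_i=\gamma_i+\tau\gamma_{\tau i}$. The Hopf $*$-algebra
$U_q(\g_0)$ is generated by elements $E_i$ and by a group of group-like
elements $K_\nu$, $\nu\in\Gamma$, with
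\begin{equation}\label{Uq}
\begin{gathered}
K_\nu^*=K_{\tau\nu},\qquad K_\nu E_i=q^{(\nu,\alpha_i)}E_iK_\nu,\qquad
\Delta E_i=E_i\ot1+K_{\gamma_i}\ot E_i,\\
(\mathrm{ad}\,E_i)^{1-a_{ij}}(E_j)=0\qquad(i\ne j),\\
E_iE_j^*-q^{-(\gamma_i,\tau\alpha_j)}E_j^*E_i
=\delta_{i,\tau j}\,\eps_i\,\frac{K_{2\alpha_i}-1}{q_i-q_i^{-1}} .
\end{gathered}
\end{equation}
With $\alpha_i$ in place of $\gamma_i$, this is the usual real form of the
Drinfeld--Jimbo algebra. The skew-symmetric map $\sigma-\sigma^t$ is a twist
supported on $\jj$, and amounts to a choice of $\mathfrak c$.

A {\bf locally compact quantum group} is a von Neumann algebra with a
comultiplication admitting left and right invariant normal semifinite faithful
weights [KV]. The $q$-deformations of compact groups and of complex groups [PW]
exist in this sense. For noncompact real forms there are obstacles. Woronowicz
[W] showed that the quantum $SU(1,1)$ does not exist at this level. Following a
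proposal of Korogodsky [Ko], Koelink and Kustermans [KK] quantized its
normalizer in $SL(2,\C)$. De Commer [DC2] recovered their quantum group by
twisting $SU_q(2)$. For general $\g_0$ he has constructed quantized group
$C^*$-algebras [DC3], but these are coideals, with no comultiplication of their
own. To our knowledge no locally compact quantum group integrating $U_q(\g_0)$
has been constructed for any other noncompact real form.

We construct one in the following cases, and {\em we assume from now on that we
are in one of them}.

\medskip
\noindent{\bf (I)} $\tau\neq\id$ and all $\eps_i=1$. Then $\g_0$ is
$\mathfrak{sl}(2m+1,\R)$, $\mathfrak{sl}(m,\HH)$, $\mathfrak{so}(2m+1,1)$ or
$\mathfrak e_{6(-26)}$.

\noindent{\bf (II)} Exactly one sign, $\eps_m$, equals $-1$. Either $\g$ is of
type $A_{2m-1}$, $\tau$ is the flip and $\g_0=\mathfrak{sl}(2m,\R)$; or $\g$ is
of type $B_m$, $\alpha_m$ is short and $\g_0=\mathfrak{so}(2m,1)$.
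\medskip

Let $(M,\Delta)$ be the von Neumann algebra of the $q$-deformation of the
compact adjoint group of $\g$. The maximal torus $T=\mathrm{Hom}(\Lambda,U(1))$
acts on $M$ by left and right translations $l_t$, $r_t$. Put
$$T_1=\{t\in T\mid t^{\alpha_i}=1\hbox{ for all }i\notin I_1\}.$$
In Section 1 we recall the coideal von Neumann subalgebra $N$ of $M$ which
quantizes the compact symmetric space attached to $\theta$.

\begin{theo}
The algebra $N$ is isomorphic to $B(\ell^2)\ot L^\infty(T_1)$. The crossed
product $F=N\rtimes_rT_1$ is a type $\mathrm I_\infty$ factor.
\end{theo}

Let $L$ be the crossed product of $M$ by the action $\vartheta_s=r_sl_s^{-1}$ of
$T_1$. It is a locally compact quantum group in which the unitaries $u_s$,
$s\in T_1$, are group-like.

\begin{theo}
There are a unitary $2$-cocycle $\Omega\in L\ot L$ and a continuous action
$\zeta$ of $T_1$ on $L$ such that $\Delta_\Omega=\Omega\Delta(\cdot)\Omega^*$
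satisfies
$$\Delta_\Omega\zeta_s=(\zeta_s\ot\id)\Delta_\Omega=(\id\ot\zeta_s)\Delta_\Omega .$$
The fixed point algebra $A$ of $\zeta$, with the restriction of $\Delta_\Omega$,
is a locally compact quantum group.
\end{theo}

For $\mathfrak{so}(2m,1)$ the torus $T_1$ is trivial, so $A$ is a cocycle twist
of the compact quantum group $SO_q(2m+1)$. The next theorem says in which sense
the quantum group that we construct integrates $U_q(\g_0)$. For a normal
functional $\omega$, we call $\lambda_\omega=(\omega\ot\id)\Delta_\Omega$ a
{\bf left translation}. The antipode is written $S$.

\begin{theo}
The algebra $U_q(\g_0)$ acts on a $\sigma$-weakly dense unital $*$-subalgebra
$\D_0$ of $A$, with the following properties.

a) $u\cdot(dd')=\sum(u_{(1)}\cdot d)(u_{(2)}\cdot d')$ and
$(u\cdot d)^*=S(u)^*\cdot d^*$.

b) The left translations preserve $\D_0$ and commute with the action.

c) The action is faithful, and the quantum group $A$ is not compact.

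d) In case (I), the only invariant elements of $\D_0$ are the scalars.
\end{theo}

We regard $A$ as the quantization of the group of real points of the adjoint
group: $PGL(n,\R)$, $PGL(m,\HH)$, $SO(2m,1)$, and so on. This group is connected
in case (I) and disconnected in case (II), which accounts for the restriction
in d). The real forms in our list are those noncompact ones for which it has a
single open orbit on the flag variety (cf.\ [M]); we shall not use this fact.
The problem remains open for the other real forms.

\medskip
\noindent{\bf Comment on proofs.} The idea that an action on a type I factor
produces a new quantum group is due to De Commer, who applied it to the quantum
projective plane [DC2]. We use his theorem that cocycle twists are locally
compact quantum groups [DC1], and the universal $K$-matrices of [BK], [BW],
[DM]. Highest weight methods for reflection equation algebras appear in [DM] and
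[DMo]. Making an action inner by inverting normal elements is a device of Joseph
[Jo].

Theorem 1 is the quantum form of the uniqueness of the open orbit. A moment
formula shows that the smaller orbits carry no Haar measure. Positivity and a
reduction to rank one then leave a single highest weight. The crossed product by
$T_1$ removes the remaining center; it corresponds to the passage from the
Iwasawa subalgebra to $\mathfrak n\oplus\mathfrak c$. For Theorem 3, we subtract
from the infinitesimal action of the compact quantum group its inner part, and
find that the remainder satisfies (\ref{Uq}).

\section{Quantum symmetric spaces: highest weight vectors}

Let $\U$ be the compact form of $U_q(\g)$. It is given by (\ref{Uq}) with
$\tau=\id$, $\eps_i=1$, $\gamma_i=\alpha_i$, and with generators $K_\lambda$ for
all $\lambda\in\Lambda\ot\R$. We write $K_i=K_{\alpha_i}$. A {\em module} is a
finite dimensional $*$-representation with weights in the weight lattice $P$.
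Scalar products are linear in the second variable. For $\lambda$ dominant,
$V^\lambda$ is the simple module of {\em lowest} weight $-\lambda$, and
$w_\lambda$ is a unit lowest weight vector. Put
$\widehat\U=\prod\mathrm{End}\,V^\lambda$. The involution $\tau$ acts on $\U$
and on $\widehat\U$.

The $R$-matrix is normalized so that
$$R\Delta(X)R^{-1}=\Delta^{op}(X),\qquad R^*=R_{21},\qquad
R(\xi\ot w_\lambda)=K_\lambda\xi\ot w_\lambda .$$
We put $R^\tau=(\tau\ot\id)R=(\id\ot\tau)R$.

For a module $V$, let $U$ be the unitary corepresentation formed by its matrix
coefficients. Let $\OO\subset M$ be spanned by the coefficients of the modules
with weights in $\Lambda$, and let $h$ be the Haar state. The action
$X\act m=(\id\ot X)\Delta(m)$ makes $\OO$ a $\U$-module $*$-algebra. Weights of
elements of $\OO$ refer to this action.

We write $P^\tau$, $\Lambda^\tau$, $W^\tau$ for the fixed points of $\tau$. If
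$V$ carries an involution $\tau_V$ with $\tau_VX\tau_V=\tau(X)$, its twining
character is
$$\ch_V(y)=\sum_{\mu\in P^\tau}\Tr(\tau_V|V_\mu)\,y(\mu)^{-1},\qquad
y\in\mathrm{Hom}(P^\tau,\C^*).$$
On $V^\lambda$, with $\lambda\in P^\tau$, we take $\tau_Vw_\lambda=w_\lambda$.
The $\ch_{V^\lambda}$ do not depend on $q$. By [Ja] they are given by a Weyl
formula, as the quotient of the alternating sums over $W^\tau$ attached to
$\lambda+\rho$ and to $\rho$. They form a basis of the $W^\tau$-invariants of
$\C[P^\tau]$, and those with $\lambda\in\Lambda^\tau$ form a basis of the
invariants of $\C[\Lambda^\tau]$.

We take the following from the literature. Let $\Theta$ be the involution of $P$
attached to the Satake diagram of $\g_0$.

\begin{prop}[{[BK], [BW], [DM]}]
There is an invertible $\KK\in\widehat\U$ such that:

(i) $\Delta(\KK)=\KK_2(R^\tau)^{-1}\KK_1R$.

(ii) $\KK^*=\tau(\KK)$ on the modules with weights in $\Lambda$.

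(iii) In the canonical bases, $\KK$ depends continuously on $q\in(0,1]$. For
$q=1$ it is a group element, and $\tau\circ\Ad\KK$ is conjugate to $\theta$ by an
inner automorphism.

(iv) $\tau_V\KK$ maps $V_\mu$ into the sum of the $V_{\Theta\mu+\beta}$,
$\beta\in(1-\Theta)\Lambda$.
\end{prop}

The element $\KK$ is the inverse of the $*$-compatible universal $K$-matrix of
[DM], for the standard parameters. In [DM] the coproduct formula contains a sign
factor. This factor is the coboundary of a central element equal to $\pm1$ on
the modules with weights in $\Lambda$, and we have absorbed that element in
$\KK$. Properties (iii) and (iv) are read off from the construction in [BK].
There the $K$-matrix is the product of braid operators, of an operator which is
diagonal on weight spaces, and of the quasi $K$-matrix. The last has its weights
in $(1-\Theta)\Lambda$, and its coefficients are Laurent polynomials in a
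fractional power of $q$ [BW].

Put $U^\tau=(\tau\ot\id)U$ and $Z=(U^\tau)^*(\KK\ot1)U$, and write
$Z(\xi,\eta)=\langle\xi,Z\eta\rangle$. Let $B\subset\OO$ be the span of these
coefficients, for the modules with weights in $\Lambda$. From
$RU_1U_2=U_2U_1R$ and Proposition 1 we get, on such modules,
\begin{equation}\label{RE}
\begin{gathered}
(\Delta\ot\id)Z=Z_2(R^\tau)^{-1}Z_1R=R_{21}Z_1(R^\tau_{21})^{-1}Z_2,\\
Z^*=(\tau\ot\id)Z,\qquad X\act Z=\tau(S(X_{(1)}))\,Z\,X_{(2)} .
\end{gathered}
\end{equation}
As $R$ is triangular, $B$ is a $*$-subalgebra. It satisfies
$\Delta(B)\subset B\ot\OO$. We define $N$ to be the weak closure of $B$ in $M$.

If $\xi,\eta$ have weights $\mu,\nu$, then $Z(\xi,\eta)$ has weight
$\nu-\tau\mu$. For $\lambda\in\Lambda$ put
$c(\lambda)=(\lambda,\lambda-\tau\lambda)/2$. For $\lambda\in\Lambda$ dominant put
$$a_\lambda=q^{c(\lambda)}Z(w_\lambda,w_\lambda),\qquad a=a_{2\rho}.$$
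Finally put $J_V=\Tr(K_{2\rho}\tau_V\KK)$.

\begin{lem}
(i) We have $a_\lambda a_{\lambda'}=a_{\lambda+\lambda'}$ and
$a_\lambda^*=a_{\tau\lambda}$. If $b\in B$ has weight $\beta$, then
\begin{equation}\label{normal}
a_\lambda b=q^{-(\lambda+\tau\lambda,\beta)}\,b\,a_\lambda .
\end{equation}

(ii) We have $(\Tr\ot\id)(K_{2\rho}\tau_VZ)=J_V1$. If $\lambda=\tau\lambda$ and
$V=V^\lambda$, then $h(a_\lambda)=J_V/\Tr_V(K_{2\rho})$.

(iii) There is $y_0\in\mathrm{Hom}(P^\tau,\C^*)$ such that $J_V=\ch_V(y_0)$ for
all $(V,\tau_V)$.
\end{lem}

\dem Let $w=w_\lambda$, $w'\in V^\lambda$, and let $\xi,\eta$ have weights
$\mu,\nu$. The two formulas for $(\Delta\ot\id)Z$ give
\begin{align}
Z(\xi\ot w,\eta\ot w)&=q^{(\lambda,\nu)-(\tau\lambda,\mu)}Z(w,w)Z(\xi,\eta),
\nonumber\\
Z(\xi\ot w,\eta\ot w')&=q^{(\lambda,\mu)-(\tau\lambda,\nu)}Z(\xi,\eta)Z(w,w').
\label{cartan}
\end{align}
This implies (i).

Put $Y=\tau_V\KK$, so that $\tau_VZ=U^*(Y\ot1)U$. The quantum trace
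$\Tr(K_{2\rho}\,\cdot)$ is invariant under conjugation by $U$. Also
$(\id\ot h)(\tau_VZ)$ commutes with $\U$, so it is a scalar when $V$ is simple.
This gives (ii).

On $V\ot V'$ the operator $Y$ equals $Y_2R^{-1}Y_1R$. Now $R$ is the image of $U$
under a homomorphism of the algebra of matrix coefficients. Hence the quantum
trace of $R^{-1}Y_1R$ in the first factor is $J_V$, and $J_{V\ot V'}=J_VJ_{V'}$.
Thus $\ch_V\mapsto J_V$ is a character of the algebra of $W^\tau$-invariants,
which proves (iii).\qed

\begin{lem}
The operator $a$ is injective on $L^2(M,h)$.
\end{lem}

\dem We apply Lemma 1 to $V=V^{2n\rho}$, $n\geq0$. By the Weyl formula, and
l'H\^opital's rule if its denominator vanishes at $y_0$, we have
$\ch_V(y_0)=\sum_jP_j(n)z_j^n$. The sum is finite, the $P_j$ are polynomials and
$z_j\neq0$. The product formula for the quantum dimension gives
$1/\Tr_V(K_{2\rho})=\sum_{k\ge0}C_kq^{nk}$ with $\sum|C_k|<\infty$. Hence, for
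small $z$,
$$h\big((1-za)^{-1}\big)=\sum_k\sum_jC_k\,Q_j(z_jq^kz),\qquad
Q_j(z)=\sum_{n\ge0}P_j(n)z^n .$$
Each $Q_j$ is a rational function with no pole other than $1$, and it vanishes at
infinity. Take a ray from $0$ which is not real and contains no $z_j^{-1}$. By
analytic continuation the identity holds along this ray. As $z\to\infty$ on it,
the right side tends to $0$ by dominated convergence. The left side tends to the
value of $h$ on the projection onto $\ker a$. Since $h$ is faithful, the lemma
follows.\qed

Each $a_\lambda$ divides a power of $a$, so it is injective as well. Consider a
normal representation of $N$ on a Hilbert space $\HHH$. Call a vector a
{\bf highest weight vector} if it is killed by every $b\in B$ whose weight
$\beta$ is such that $\beta+\tau\beta$ is a nonempty sum of simple roots. These
vectors form the range of a projection $p\in N$, which commutes with the
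$a_\lambda$.

\begin{lem}
(i) The map $\lambda\mapsto a_\lambda p$ extends to a homomorphism from $\Lambda$
to the invertible elements of $pNp$. If $\eta$ has weight $\nu$, then
\begin{equation}\label{HC}
pZ(\xi,\eta)p=\langle\xi,\eta\rangle\,q^{-c(\nu)}\,a_{-\nu}p .
\end{equation}
In particular $pNp$ is commutative and is generated by the $a_\lambda p$.

(ii) The joint spectrum of the $a_\lambda p$, $\lambda\in\Lambda^\tau$, is a
finite set $\mathcal X$ of real characters of $\Lambda^\tau$. For
$x\in\mathcal X$, the character $y(\lambda)=x(\lambda)q^{-(2\rho,\lambda)}$ is
$W^\tau$-conjugate to the restriction of $y_0$.

(iii) Let $p=\sum p_x$ be the spectral decomposition, and let $\bar p_x$ be the
central support of $p_x$. The $\bar p_x$ are orthogonal, with sum $1$. In every
nonzero normal representation of $N\bar p_x$, we have
$\|a_\lambda\|=|x(\lambda)|$ for all dominant $\lambda\in\Lambda^\tau$.
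\end{lem}

\dem Take $\kappa\in\Lambda^\tau$ sufficiently dominant. Then $V\ot V^\kappa$
contains a lowest weight vector
$\tilde\eta=\eta\ot w_\kappa+\sum\eta'\ot w'$, where the $w'$ have weights larger
than $-\kappa$. We have $Z(w_\kappa,w')p=0$. So, for $\xi$ of weight $\mu$,
(\ref{cartan}) gives
$$Z(\xi\ot w_\kappa,\tilde\eta)\,p=q^{(\kappa,\mu-\nu)}Z(\xi,\eta)\,a_\kappa p .$$
On the other hand $Z$ preserves the simple submodule generated by $\tilde\eta$.
If $\xi'$ is a weight vector of this submodule which is not of lowest weight, then
$pZ(\xi',\tilde\eta)=0$. Hence
$$p\,Z(\xi\ot w_\kappa,\tilde\eta)=\langle\xi,\eta\rangle\,q^{-c(\nu)}\,
p\,a_{\kappa-\nu}.$$
Comparing the two formulas, we see that $a_{\kappa-\nu}a_\kappa^{-1}$ is bounded on
the range of $p$ and that (\ref{HC}) holds. This proves (i).

By (\ref{HC}) and Lemma 1 (ii), we have $J_V=\ch_V(y)$ whenever $V$ has its
weights in $\Lambda$. This gives (ii).

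The $\bar p_x$ are orthogonal because $pNp$ is commutative. Let
$\lambda\in\Lambda^\tau$ be regular and dominant. In a nonzero normal
representation of $N$, the spectral subspace of $|a_\lambda|$ for the interval
$(q\|a_\lambda\|,\|a_\lambda\|]$ is nonzero by Lemma 2. By (\ref{normal}) it
consists of highest weight vectors. Hence $\sum\bar p_x=1$, and the norm formula
holds for regular $\lambda$. The range of $\bar p_x$ is spanned by the joint
eigenvectors $b\xi$, with $\xi$ in the range of $p_x$. Applying the formula to
$n\lambda+2\rho$ and letting $n\to\infty$, we get it for every dominant
$\lambda$.\qed

On $\V=Bp\HHH$ the $a_\lambda$ are bijective, so $a_\lambda$ is defined there for
all $\lambda\in\Lambda$. Put $\varsigma_i=q^{4(\rho,\alpha_i)}$, and define on $\V$
$$e_i=(\varsigma_i-1)^{-1}a^{-1}(E_i\act a).$$
This operator has an adjoint $e_i^*$ on $\V$, and $e_ip=0$.

\begin{lem}
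The $e_i$ satisfy the quantum Serre relations. For $b\in B$ we have, on $\V$,
\begin{gather}
E_i\act b=e_ib-(K_i\act b)e_i,\qquad E_i^*\act b=e_i^*b-(K_i\act b)e_i^*,
\label{inner}\\
e_ie_j^*-q^{-(\alpha_i,\alpha_j)}e_j^*e_i=
\frac{\delta_{i,\tau j}\,q^{c(\alpha_i)}a_{-\alpha_i}-\delta_{ij}}{q_i-q_i^{-1}} .
\label{ee}
\end{gather}
\end{lem}

\dem Let $b$ have weight $\beta$. Apply $E_i$ to $ab=q^{-4(\rho,\beta)}ba$, and
move $a$ to the left by (\ref{normal}). One obtains
$$(1-\varsigma_i)\,a\,(E_i\act b)=(1-\varsigma_i)\,a\,
\big(e_ib-q^{(\alpha_i,\beta)}be_i\big).$$
This is the first formula of (\ref{inner}). The second is its adjoint.

A Serre element is skew-primitive. So, by (\ref{inner}), the corresponding
polynomial in the $e_i$ commutes up to scalars with the weight vectors of $B$.
It kills the highest weight vectors, hence it vanishes on $\V$.

Let $C$ be the difference of the two sides of (\ref{ee}). The relation between
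$E_i$ and $E_j^*$ in $\U$, together with (\ref{inner}) and (\ref{normal}), gives
$Cb=q^{(\alpha_i+\alpha_j,\beta)}bC$. Thus $C$ preserves the highest weight
vectors, and it suffices to show that $pCp=0$. We compute
$p(E_iE_j^*\act a)p$ in two ways.

By (\ref{inner}) it equals $(1-\varsigma_j)\,pe_ie_j^*p\,a$. Next, put
$w=w_{2\rho}$ and
$$n_i=\|E_iw\|^2=q_i^2(1-\varsigma_i^{-1})/(q_i-q_i^{-1}).$$
By (\ref{RE}) we have $E_j^*\act a=-\varsigma_j^{1/2}Z(E_{\tau j}w,w)$, and then
$$E_iE_j^*\act a=-(\varsigma_i\varsigma_j)^{1/2}q^{-(\alpha_i,\alpha_j)}
\big(Z(E_{\tau j}w,E_iw)-\delta_{ij}n_ia\big).$$
By (\ref{HC}),
$pZ(E_{\tau j}w,E_iw)p=\delta_{i,\tau j}\,n_iq^{-c(\alpha_i)}a_{-\alpha_i}ap$.
Since $2c(\alpha_i)=(\alpha_i,\alpha_i)-(\alpha_i,\tau\alpha_i)$, the comparison
gives $pCp=0$.\qed

\section{Quantum symmetric spaces: the type I factor}

Extend $\eps$ to a character of $\Lambda$. In case (I) it is trivial. In case
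(II), the lattice $\Lambda^\tau$ has a basis $\varpi_1,\dots,\varpi_m$ on which
$W^\tau$ acts by signed permutations. Here $\varpi_m=\alpha_m$, and for $j<m$ the
difference $\varpi_j-\varpi_{j+1}$ is $\alpha_j+\tau\alpha_j$ in type $A$ and
$\alpha_j$ in type $B$. Thus $\eps(\varpi_j)=-1$ for all $j$. In both cases
{\em the restriction of $\eps$ to $\Lambda^\tau$ is $W^\tau$-invariant}.

\medskip
\noindent{\em Beginning of the proof of Theorem 1.} We show that $\mathcal X$ has
only one element.

\begin{lem}
Let $x\in\mathcal X$, and let $y$ be as in Lemma 3.

(i) The sign of $y$, and hence that of $x$, is $\eps$.

(ii) If $\eps_i=1$, then $y(\alpha_i+\tau\alpha_i)>1$.

(iii) In case (II), $y(\varpi_j)=-1$ for some $j$.
\end{lem}

\dem By Proposition 1 (iii), the $W^\tau$-orbit of the restriction of $y_0$ to
$\Lambda^\tau$ depends continuously on $q\in(0,1]$. At $q=1$ it is the orbit of
$\eps$, which is a point. For $q<1$ it consists of real characters, by Lemma 3.
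Their signs are locally constant in $q$, which gives (i).

The matrix $(pe_je_k^*p)$, with $j,k\in\{i,\tau i\}$, is positive. It is computed
by (\ref{ee}). If $\tau i=i$ we get $1-x(\alpha_i)^{-1}\ge0$, so that
$x(\alpha_i)\ge1$ by (i). If $\tau i\neq i$ we get
$x(\alpha_i+\tau\alpha_i)\ge q^{2c(\alpha_i)}$. In both cases
$y(\alpha_i+\tau\alpha_i)\ge q^{2c(\alpha_i)-4d_i}$. As $c(\alpha_i)\le3d_i/2$,
this proves (ii).

For (iii), take $V=V^\lambda$ with $\lambda=(\varpi_1+\dots+\varpi_m)/2$. Its
$\tau$-fixed weights form a single $W^\tau$-orbit, so
$$\ch_V(y_0)^2=\prod_j\big(y(\varpi_j)+2+y(\varpi_j)^{-1}\big).$$
In type $A$ we have $\Theta=-1$, and in type $B$ the map $\Theta$ is the
reflection in $\varpi_1$. In neither case does $(1-\Theta)\mu$ lie in
$(1-\Theta)\Lambda$ for a weight $\mu$ of $V$. So $J_V=0$, by Proposition 1
(iv).\qed

\begin{lem}
The set $\mathcal X$ has one element.
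\end{lem}

\dem Fix $i$. Let $\OO_i$ be the restriction of $\OO$ to the subalgebra generated
by $E_i,E_i^*,K_i^{\pm1}$. Let $M_i$ be its von Neumann algebra and $h_i$ its
Haar state. The coproduct induces a normal action $\Delta_i:N\to N\ot M_i$.
Suppose that $x,x'\in\mathcal X$ and that
$$Q=(\bar p_x\ot1)\Delta_i(\bar p_{x'})\neq0 .$$
This projection commutes with $\Delta_i(N)$.

Let $\lambda\in\Lambda^\tau$ be dominant and orthogonal to $\alpha_i$. Then
$\Delta_i(a_\lambda)=a_\lambda\ot1$, by (\ref{inner}). By Lemma 3 (iii), the norm
of this operator on the range of $Q$ is $|x'(\lambda)|$, and it is at most
$|x(\lambda)|$. On the other hand $\Delta_i(B)(1\ot\OO_i)$ spans $B\ot\OO_i$. So
the range of $p_x\ot1$ is cyclic for $\Delta_i(B)$ in the range of
$\bar p_x\ot1$, and therefore $Q(p_x\ot1)\neq0$. Thus $x(\lambda)$ is an
eigenvalue of $a_\lambda\ot1$ on the range of $Q$. We conclude that
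$|x(\lambda)|=|x'(\lambda)|$.

It follows that $\log|y'|-\log|y|$ is proportional to
$(\alpha_i+\tau\alpha_i,\cdot)$. These two linear forms are $W^\tau$-conjugate, so
they have the same length. In view of Lemma 5 (i), $y'$ is either $y$ or its image
under the reflection in $\alpha_i+\tau\alpha_i$. If $\eps_i=1$, Lemma 5 (ii) forces
$y'=y$.

If $i=m$ in case (II) and $y'\neq y$, then $|y(\varpi_m)|\neq1$. Lemma 5 (ii),
applied to $y$ and $y'$, gives
$$|y(\varpi_1)|>\dots>|y(\varpi_{m-1})|>
\max\big(|y(\varpi_m)|,|y(\varpi_m)|^{-1}\big).$$
This contradicts Lemma 5 (iii). Hence $x'=x$ in all cases.

We have shown that $\bar p_x\ot1\le\Delta_i(\bar p_x)$. So
$\bar p_x\le(\id\ot h_i)\Delta_i(\bar p_x)$. Both sides have the same value under
$h$, hence they are equal. Thus $\bar p_x$ is invariant under all the rank one
subgroups. It is therefore a scalar, and $\bar p_x=1$.\qed

\noindent{\em End of the proof of Theorem 1.} By (\ref{normal}) and
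$|a_\lambda|^2=a_{\lambda+\tau\lambda}$, the phase of $a_\lambda$ commutes with
$B$. It is thus a central unitary of $N$. For $i\in I_1$, let
$z_{\alpha_i-\tau\alpha_i}$ be the phase of $a_{-\alpha_i}$. This defines a
homomorphism $\beta\mapsto z_\beta$ from $\Lambda^-$ to the central unitaries of
$N$, with $r_t(z_\beta)=t^\beta z_\beta$.

By Lemmas 3 and 6, the $z_\beta p$ generate $pNp$. Restriction identifies
$\Lambda^-$ with the dual of $T_1$, and $h(z_\beta p)=0$ for $\beta\neq0$. Hence
$pNp\simeq L^\infty(T_1)$, with $T_1$ acting by translations. So
$pFp=L^\infty(T_1)\rtimes T_1$ is a type I factor. As $p$ has central support $1$,
the algebra $F$ is a type I factor, and $N$ is of type I with center
$L^\infty(T_1)$.

Choose $i$ such that $\tau i\neq i$ or $\eps_i=-1$. By (\ref{ee}),
$\|e_i^*\xi\|^2\ge(q_i^{-1}-q_i)^{-1}\|\xi\|^2$ on $\V$. So the ranges of the
$e_i^{*n}p$ give infinitely many projections equivalent to $p$. They are
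orthogonal, since they lie in distinct eigenspaces of $a$. The theorem
follows.\qed

We write $F=B(H)$, and denote by $v_s$, $s\in T_1$, the canonical unitaries of the
crossed product. Let $\xi_0$ be a unit vector of $pH$ fixed by the $v_s$. The
$z_\beta\xi_0$ form an orthonormal basis of $pH$. The space $H_0=B\xi_0$ contains
them and is dense in $H$.

By (\ref{HC}), the state of $B$ defined by $\xi_0$ is $T$-invariant. So $H_0$ is
graded by $\Lambda$, with $\xi_0$ of weight $0$. The grading gives a unitary
representation $v_t$ of $T$ which extends that of $T_1$. It also gives operators
$k^\lambda$ on $H_0$, equal to $q^{(\lambda,\beta)}$ in weight $\beta$. The
operators $e_i$, $e_i^*$, $z_\beta$ preserve $H_0$, and
\begin{equation}\label{ak}
a=x(2\rho)\,k^{-4\rho},\qquad
a_{-\alpha_i}\in\R_{>0}\;\eps_i\,k^{\alpha_i+\tau\alpha_i}z_{\alpha_i-\tau\alpha_i}.
\end{equation}
Put $\Pi=\int_{T_1}v_s\,ds$. This projection has infinite rank, since its range
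contains the vectors $(z_{\sigma\alpha_i}e_i^*)^n\xi_0$, with $i$ as above. The
projection onto $\C\xi_0$ is $f_0=p\Pi$.

\section{The quantum group: twisting and descent}

The $\vartheta_s$ are automorphisms of the compact quantum group $M$. So
$L=M\rtimes T_1$, with $\Delta(u_s)=u_s\ot u_s$, is a locally compact quantum
group. Its left and right Haar weight is the dual weight of $h$ (see [VV]). We
extend $l_t$ and $r_t$ to $L$ so that they fix the $u_s$.

On $M$ we have $\Delta r_s=(r_s\ot\vartheta_s)\Delta$. Therefore
$$\Phi(n)=\Delta(n)\quad(n\in N),\qquad\Phi(v_s)=v_s\ot u_s$$
defines an action $\Phi:F\to F\ot L$. It satisfies
$(\id\ot r_t)\Phi=\Phi\circ\Ad v_t$ for $t\in T$.

We shall use the following consequence of Soibelman's description of the
representations of $\OO$ (see [To]):
\begin{equation}\label{center}
\hbox{\em the center of $M$ is $L^\infty(T)$, with the $r_t$ acting by translations.}
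\end{equation}

\begin{lem}
There is a unitary $\mathcal G\in F\ot L$ such that
$\Phi(f)=\mathcal G^*(f\ot1)\mathcal G$ for all $f\in F$.
\end{lem}

\dem It suffices to show that $Q=\Phi(f_0)$ and $f_0\ot1$ are equivalent, for one
then transports a system of matrix units. Both projections have central support
$1$. The second is properly infinite, since $L$ contains $N$. As the predual is
separable, it remains to see that $Q$ is properly infinite.

Let $c$ be the largest central projection of $L$ such that $(1\ot c)Q$ is finite.
The $r_t$ and the dual action on $L$ carry $Q$ to equivalent projections, so they
fix $c$. Hence $c$ is a $T$-invariant central projection of $M$. By
(\ref{center}) it is $0$ or $1$.

Suppose that $Q$ is finite. Let $\omega$ be the normal state of $L$ with
$\omega(mu_s)=h(m)$. It is the vector state of
$\eta=1\ot1\in L^2(M)\ot L^2(T_1)$, and $(\id\ot\omega)(Q)=h(p)\Pi$. Choose an
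orthonormal sequence $(\xi_n)$ in the range of $\Pi$, and put
$$w_n=(|\xi_0\rangle\langle\xi_n|\ot1)\,Q .$$
Then $w_n\to0$ strongly. Since $Q$ is finite, $w_n^*\to0$ strongly as well ([Sa],
2.5.6). But $\|w_n^*(\xi_0\ot\eta)\|^2=h(p)>0$. Hence $c=0$.\qed

\noindent{\em Proof of Theorem 2.} The identity
$(\Phi\ot\id)\Phi=(\id\ot\Delta)\Phi$ shows that
$$\mathcal G_{13}\mathcal G_{12}=(1\ot\Omega)\,(\id\ot\Delta)(\mathcal G)$$
for a unitary $\Omega\in L\ot L$. Computing
$\mathcal G_{14}\mathcal G_{13}\mathcal G_{12}$ in two ways gives
$$(\Omega\ot1)(\Delta\ot\id)(\Omega)=(1\ot\Omega)(\id\ot\Delta)(\Omega).$$
De Commer's theorem [DC1] states that, for any unitary $2$-cocycle on a locally
compact quantum group, the twisted coproduct again has Haar weights. So
$(L,\Delta_\Omega)$ is a locally compact quantum group.

For $w\in F\ot L$ put
$$\iota(w)=\mathcal G^*w\mathcal G,\qquad
\Psi(w)=\mathcal G_{13}^*(\id\ot\Delta_\Omega)(w)\mathcal G_{13}.$$
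Then
\begin{equation}\label{Psi}
(\id\ot\Delta)\iota=(\iota\ot\id)\Psi,\qquad
\Psi\circ(\id\ot\lambda_\omega)=(\id\ot\lambda_\omega\ot\id)\circ\Psi .
\end{equation}

For $t\in T$ put $\tilde r_t=\iota^{-1}(\id\ot r_t)\iota$. On $F\ot1$ it coincides
with $\Ad v_t$. Hence
$$\tilde r_t=\Ad v_t\ot\zeta_t$$
for a continuous action $\zeta$ of $T$ on $L$. By (\ref{Psi}),
$\Psi\tilde r_t=(\id\ot\id\ot r_t)\Psi$. As $\Psi$ is injective, it follows that
$\tilde r_t$ commutes with $\id\ot\lambda_\omega$. This means that
$\Delta_\Omega\zeta_t=(\id\ot\zeta_t)\Delta_\Omega$.

Now let $s\in T_1$. Then $\Ad u_s^*\circ r_s=l_s$, so
$$\iota(\id\ot\zeta_s)\iota^{-1}=\Ad\Phi(v_s^*)\circ(\id\ot r_s)=\Ad v_s^*\ot l_s .$$
Since $\Delta l_s=(l_s\ot\id)\Delta$, (\ref{Psi}) gives
$\Psi(\id\ot\zeta_s)=(\id\ot\zeta_s\ot\id)\Psi$. This means that
$\Delta_\Omega\zeta_s=(\zeta_s\ot\id)\Delta_\Omega$.

The two identities show that $\Delta_\Omega(A)\subset A\ot A$, where $A$ is the
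fixed point algebra of $T_1$. If $\varphi$ is the left Haar weight and $m\geq0$,
then
$$\varphi(\zeta_sm)1=(\id\ot\varphi)(\zeta_s\ot\id)\Delta_\Omega(m)=\varphi(m)1 .$$
So $\varphi$ is invariant under the conditional expectation
$\int_{T_1}\zeta_s\,ds$. Its restriction to $A$ is therefore semifinite, and it is
left invariant. The right Haar weight is treated in the same way.\qed

\section{The quantum group: invariant differential operators}

Let $\widetilde\U$ be generated by $\U$ and by the characters
$\chi_\beta(s)=s^\beta$ of $T_1$, regarded as central unitary group-like elements.
Note that $\chi_\beta=\chi_{\sigma\beta}$. We give $\widetilde\U$ the coproduct
$$\Delta E_i=E_i\ot1+g_i\ot E_i,\qquad g_i=K_i\chi_{\alpha_i}^{-1}.$$
Let $L_c$ be spanned by the elements $m\int\chi_\beta(s)u_s\,ds$, $m\in\OO$. The
formulas
$$X\act(mu_s)=(X\act m)u_s\quad(X\in\U),\qquad
\chi_\beta\act(mu_s)=s^\beta mu_s$$
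make $L_c$ a $\widetilde\U$-module $*$-algebra. They also define a
$*$-representation of $\widetilde\U$ on the dense subspace $L_c$ of
$L^2(L)=L^2(M)\ot L^2(T_1)$.

Let $\FF$ be the span of the vector functionals $\omega_{\xi,\eta}$, with
$\xi,\eta\in L_c$. It is dense in $L_*$, and $\FF*\FF=\FF$. For $\omega\in\FF$ and
$X\in\widetilde\U$, the functional $m\mapsto\omega(X\act m)$ on $L_c$ is an element
$\omega X$ of $\FF$. Indeed
\begin{equation}\label{form}
\omega_{\xi,\eta}X=\sum\omega_{X_{(1)}^*\act\xi,\;S(X_{(2)})\act\eta}.
\end{equation}

Let $M'$ be any von Neumann algebra, and let $w,w'\in M'\ot L$. We write
$X\act w=w'$ if $(\id\ot\omega)(w')=(\id\ot\omega X)(w)$ for all $\omega\in\FF$.
This relation is $\sigma$-weakly closed in $(w,w')$. It is preserved by normal
completely bounded maps applied to $M'$. We call $w$ {\bf smooth} if $X\act w$
exists for all $X$.

\begin{lem}
(i) The smooth elements form a $\widetilde\U$-module $*$-algebra.

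(ii) We have $X\act w=w'$ if and only if
$X\act(\id\ot\Delta)(w)=(\id\ot\Delta)(w')$.
\end{lem}

\dem In (i), only the product needs an argument. Let $M'$ act on $H'$. Let
$\HHH^\infty$ be the intersection of the domains of the closures of the
$X\in\widetilde\U$ in $H'\ot L^2(L)$. The algebra $\U$ acts by a direct sum of
finite dimensional representations, and the $\chi_\beta$ act boundedly. Hence the
algebraic tensor product $H'\odot L_c$ is dense in $\HHH^\infty$ for the graph
norms, and the closure of $X$ is the adjoint of $X^*$.

By (\ref{form}), a smooth $w$ satisfies $Xw=\sum(X_{(1)}\act w)X_{(2)}$ as forms on
$H'\odot L_c$. So $w$ preserves $\HHH^\infty$, and the identity holds there. The
Leibniz rule follows by composing two such identities and using (\ref{form})
again.

Assertion (ii) follows from $(\omega'*\omega)X=\omega'*(\omega X)$ and
$\FF*\FF=\FF$.\qed

For a group-like element $g=K_\lambda\chi_\beta$, put
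$k_g=k^\lambda z_{\sigma\beta}^{-1}$, and put $k_i=k_{g_i}$. These operators on $H_0$
commute up to positive scalars, and $k_i^*$ is a positive multiple of $k_{g_i^*}$.
For an operator $f$ on $H_0$ we set
\begin{equation}\label{innerF}
g\act f=k_gfk_g^{-1},\qquad E_i\act f=e_if-(g_i\act f)e_i,\qquad
E_i^*\act f=e_i^*f-(g_i^*\act f)e_i^* .
\end{equation}
Let $F_c=Bf_0B$. It is the span of the operators $|\xi\rangle\langle\eta|$, with
$\xi,\eta\in H_0$.

\begin{lem}
Let $F^\infty$ be the set of those $f\in F$ preserving $H_0$ for which the following
holds. For each word $X$ in the generators, the operator $X\act f$ given by
(\ref{innerF}) is bounded and $X\act\Phi(f)=\Phi(X\act f)$. Then $F^\infty$ is an
algebra. It contains $B$, $F_c$ and the projections onto the eigenspaces of $a$.
\end{lem}

\dem It is an algebra by Lemma 8, and it contains $B$ by Lemma 4. It contains the
$v_s$: on $\Phi(v_s)=v_s\ot u_s$ the $E_i$ and $E_i^*$ act by $0$, the $K_\lambda$ by
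$1$ and $\chi_\beta$ by $s^\beta$, in agreement with (\ref{innerF}). By integration it
contains $\Pi$.

The spectrum of $a$ accumulates only at $0$. Given an eigenvalue, choose a real
polynomial $\psi$ which vanishes at $0$, equals $1$ at this eigenvalue, and has modulus
less than $1$ on the rest of the spectrum. For a given word $X$, the element
$X\act\psi(a)^n$ is a finite sum of terms $b\,a^{-l}\psi(a)^nb'$, where $b,b'\in B$ and
$l$ do not depend on $n$. These terms converge in norm as $n\to\infty$. So the spectral
projection belongs to $F^\infty$. In particular $p$ and $f_0=p\Pi$ belong to it.\qed

\noindent{\em Beginning of the proof of Theorem 3.} Let $\E$ be the set of
$w\in F\ot L$ such that $\iota(w)$ is smooth, with the action of $\widetilde\U$
transported by $\iota$. It is a $\sigma$-weakly dense $*$-subalgebra. By Lemma 9 it
contains $F_c\ot1$, on which the action is (\ref{innerF}). Hence
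$$F_c\,\E\,F_c=F_c\odot\D,\qquad\hbox{where }\ \D=\{d\in L\mid f_0\ot d\in\E\}.$$
The set $\D$ is a dense unital $*$-subalgebra of $L$, and $F_c\odot\D$ is stable under
$\widetilde\U$. By (\ref{Psi}) and Lemma 8 (ii), the maps $\id\ot\lambda_\omega$ preserve
$\E$ and commute with $\widetilde\U$.

We now compute with operators on the vector space $F_c\odot\D$. The algebra
$\widetilde\U$ acts on it. So do $F_c$, $\D$ and the $e_i$, $e_i^*$, $k_g$, by left
multiplication. The Leibniz rule and (\ref{innerF}) show that
$$\kappa_g=k_g^{-1}g,\qquad X_i=k_i^{-1}(E_i-e_i),\qquad
\bar X_i=(k_i^*)^{-1}(E_i^*-e_i^*)$$
commute with $F_c$. Hence they commute with all the $e_j$, $e_j^*$ and $k_{g'}$.

For $d\in\D$ define
$$g\cdot d=\kappa_gd\kappa_g^{-1},\qquad D_id=X_id-(g_i\cdot d)X_i,\qquad
\bar D_id=\bar X_id-(g_i^*\cdot d)\bar X_i .$$
If $f\in F_c$ and $w=f\ot d$, the Leibniz rule gives
\begin{equation}\label{Dform}
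f\ot g\cdot d=k_g^{-1}(g\act w)k_g,\qquad
f\ot D_id=k_i^{-1}\big(E_i\act w-e_iw+(g_i\act w)e_i\big),
\end{equation}
and a similar formula for $\bar D_i$. The right sides lie in $F_c\odot\D$ and are
$F_c$-bilinear in $f$. So $g\cdot d$, $D_id$ and $\bar D_id$ are elements of $\D$.

By (\ref{Dform}), these operations commute with the $\lambda_\omega$. Taking adjoints in
(\ref{Dform}) gives
\begin{equation}\label{star}
(g\cdot d)^*=(g^*)^{-1}\cdot d^*,\qquad
(D_id)^*=-\bar D_i\big((g_i^*)^{-1}\cdot d^*\big).
\end{equation}
Finally, the group-like elements act by commuting automorphisms, and the definition gives
$$D_i(dd')=(D_id)d'+(g_i\cdot d)D_id',$$
with a similar rule for $\bar D_i$.

For $g=K_\lambda\chi_\beta$ put $\nu(g)=(1-\sigma^t)\lambda-\sigma\beta$. The first term
is fixed by $\tau$, and the second changes sign. So $\nu(g^*)=\tau\nu(g)$. Also
$\nu(g_i)=\gamma_i$.

\begin{lem}
We have $gD_jg^{-1}=q^{(\nu(g),\alpha_j)}D_j$ on $\D$. The $D_j$ satisfy the Serre
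relations of (\ref{Uq}). There are numbers $t_i=t_{\tau i}>0$ such that
$$D_i\bar D_j-q^{-(\gamma_i,\tau\alpha_j)}\bar D_jD_i
=\delta_{i,\tau j}\,\eps_it_i\,\frac{g_ig_j^*-1}{q_i-q_i^{-1}} .$$
\end{lem}

\dem Conjugation by $g=K_\lambda\chi_\beta$ multiplies $E_j$ and $e_j$ by
$q^{(\lambda,\alpha_j)}$. It multiplies $k_j$ by
$q^{(\lambda,\sigma\alpha_j)+(\sigma\beta,\alpha_j)}$. With the same computation for
$\bar X_j$, we obtain
\begin{equation}\label{weights}
\kappa_gX_j\kappa_g^{-1}=q^{(\nu(g),\alpha_j)}X_j,\qquad
\kappa_g\bar X_j\kappa_g^{-1}=q^{-(\nu(g),\tau\alpha_j)}\bar X_j .
\end{equation}
This gives the first assertion.

Write $E_i=e_i+Y_i$, with $Y_i=k_iX_i$. Then $Y_ie_j=q^{(\alpha_i,\alpha_j)}e_jY_i$. The
Serre element $\mathsf s$ attached to $i\ne j$ is skew-primitive, so
$\mathsf s(E)=\mathsf s(e)+\mathsf s(Y)$. By Lemma 4 we get $\mathsf s(Y)=0$. Now
$\mathsf s(Y)=k_i^{1-a_{ij}}k_j\,\mathsf s'(X)$, where $\mathsf s'$ is the Serre element
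for the braiding $q^{(\gamma_i,\alpha_j)}$ given by (\ref{weights}). Hence
$\mathsf s'(X)=0$. The element $\mathsf s'$ is also skew-primitive. So, for a suitable
group-like $g$,
$$\mathsf s'(D)d=\mathsf s'(X)d-(g\cdot d)\mathsf s'(X)=0 .$$

Next put $C=X_i\bar X_j-q^{-(\gamma_i,\tau\alpha_j)}\bar X_jX_i$. Substitute
$E_i=e_i+k_iX_i$ and $E_j^*=e_j^*+k_j^*\bar X_j$ in
$$E_iE_j^*-q^{-(\alpha_i,\alpha_j)}E_j^*E_i
=\delta_{ij}\frac{g_ig_i^*-1}{q_i-q_i^{-1}} .$$
The mixed terms cancel, and (\ref{ee}) gives
$$(q_i-q_i^{-1})\,k_ik_j^*\,C=\delta_{ij}\,g_ig_i^*
-\delta_{i,\tau j}\,q^{c(\alpha_i)}a_{-\alpha_i}.$$
By (\ref{ak}), $q^{c(\alpha_i)}a_{-\alpha_i}=\eps_it_ik_ik_{\tau i}^*$ for some $t_i>0$.
Taking adjoints shows that $t_{\tau i}=t_i$. Thus
$$(q_i-q_i^{-1})\,C=\delta_{ij}\,(k_ik_i^*)^{-1}g_ig_i^*-\delta_{i,\tau j}\,\eps_it_i .$$

We have $(\gamma_i,\tau\alpha_j)=(\tau\gamma_j,\alpha_i)$. Using this and (\ref{weights}),
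one finds that the left side of the last formula of the lemma sends $d$ to
$Cd-(g_ig_j^*\cdot d)C$. The first term of $C$ implements $g_ig_i^*$ on $\D$, so it
contributes nothing. The second term gives the required value.\qed

\noindent{\em Continuation of the proof of Theorem 3: a) and b).} The automorphisms
$\tilde r_t$ preserve $\E$ and commute with the group-like elements. They satisfy
$\tilde r_t(E_i\act w)=t^{\alpha_i}E_i\act\tilde r_t(w)$. By (\ref{Dform}), $\zeta_t$
preserves $\D$ and
$$\zeta_tD_i=t^{\alpha_i-\sigma\alpha_i}D_i\zeta_t .$$
In particular $\zeta_s$ commutes with $D_i$ for $s\in T_1$, and likewise with $\bar D_i$.

Smoothness is preserved when one averages $\zeta_t$ against a character of $T$ or of $T_1$.
So $\D_0=\D\cap A$ is dense in $A$. It is stable under the $g$, $D_i$, $\bar D_i$ and
$\lambda_\omega$. If $\zeta_t(d)=t^\beta d$ for all $t\in T$, then
$K_\lambda\cdot d=q^{(\lambda,\beta)}d$. The weights $\beta$ which occur in $A$ lie in
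$\ker\sigma$.

If $\nu(g)=0$, then $g=K_\lambda$ with $\lambda$ orthogonal to $\ker\sigma$, so $g$ acts
trivially on $\D_0$. We may therefore let $K_{\nu(g)}$ act as $g$, $E_i$ as
$t_i^{-1/2}D_i$ and $E_i^*$ as $t_i^{-1/2}\bar D_i$. The relations (\ref{Uq}) hold by
Lemma 10, and their adjoints hold by (\ref{star}). This proves a) and b).

\medskip
\noindent{\em Proof of c).} Let $\beta\in\ker\sigma$. By (\ref{center}), $M$ has a central
unitary $c$ with $r_t(c)=t^\beta c$. It is unique up to a scalar, so
$\vartheta_s(c)=s^{\beta'}c$ for some $\beta'\in\Lambda^-$. The unitary
$z_{\beta'}^*\ot c$ commutes with $\Phi(F)$. Hence it equals $\iota(1\ot m)$, for some
$m\in A$ with $\zeta_t(m)=t^\beta m$. By averaging, $\D_0$ contains a nonzero element of
weight $\beta$.

Take for $\beta$ the root $\alpha_i$ or $\tau\alpha_i$ which lies in $\ker\sigma$. We see
that $K_{2\alpha_i}K_{2\tau\alpha_i}$ acts nontrivially, and hence so does $K_{2\alpha_i}$.
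By (\ref{Uq}), all the $E_i$ and $E_i^*$ act by nonzero operators. By (\ref{Uq}) again, so
does $K_\nu-1$ for $\nu\neq0$.

Let $\mathcal J$ be the kernel of the action, and let $u\in\mathcal J$. By a) and b),
$$\sum\Delta_\Omega(u_{(1)}\cdot d)\,(1\ot u_{(2)}\cdot d')=0\qquad(d,d'\in\D_0).$$
In any locally compact quantum group, the map $m\ot m'\mapsto\Delta(m)(1\ot m')$ is
injective on the algebraic tensor product. Indeed, suppose that it kills
$\sum m_k\ot m_k'$. Writing $\Delta$ by means of the multiplicative unitary, we get
$\sum m_k\hat m\,m_k'=0$ for every $\hat m$ in the dual algebra. We may multiply this on the
left by elements of the commutant. The products of the commutant by the dual algebra span a
$\sigma$-weakly dense space of operators [VD]. So $\sum m_k\,b\,m_k'=0$ for every bounded
operator $b$, and $\sum m_k\ot m_k'=0$.

It follows that $\mathcal J$ is a coideal. If it is nonzero, it contains a nonzero
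skew-primitive element ([Mo], 5.3 and 5.4). Up to a group-like factor, such an element is a
linear combination of some $K_\nu-1$ and of generators $E_i$, $E_j^*$ ([AS], Section 4).
These have distinct weights under conjugation by $\Gamma$, so one of them lies in
$\mathcal J$. We have just excluded this. Hence the action is faithful.

Suppose that $A$ is compact. By b), its Haar state is invariant under $U_q(\g_0)$, so the
action on $\D_0$ is a $*$-representation. The Peter--Weyl projections are left
translations. Hence the finite dimensional $*$-representations of $U_q(\g_0)$ separate its
points. Choose $i$ with $\tau i\ne i$ or $\eps_i=-1$. In a finite dimensional
$*$-representation, $E_i$ is nilpotent. If $\tau i\neq i$, then $E_iE_i^*$ is a positive
multiple of $E_i^*E_i$, so $E_i=0$. If $\eps_i=-1$, then $E_i=0$ because
$U_q(\mathfrak{su}(1,1))$ has no irreducible $*$-representation of finite dimension greater
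than $1$. This is a contradiction.

\medskip
\noindent{\em End of the proof of Theorem 3: d).} Assume that we are in case (I), and let
$d\in\D_0$ be invariant. Its weights under $\zeta$ lie in $\ker\sigma$ and are orthogonal to
$\Lambda^\tau$, so they vanish. Hence every group-like element of $\widetilde\U$ fixes $d$.
Put $Y=\iota(1\ot d)$, which commutes with $\Phi(F)$. By (\ref{Dform}),
\begin{equation}\label{Y}
X\act(\Phi(f)Y)=\Phi(X\act f)Y\qquad(f\in F_c).
\end{equation}
Let $f$ increase to $1$ through $T$-invariant projections of $F_c$. We find that $Y$ is fixed
by the group-like elements.

Let $p_n$ and $p_n'$ be the spectral projections of $|a|$ for $[q^n,\infty)$ and
$[\varsigma_iq^n,\infty)$. Then $p_ne_i=e_ip_n'$, and both this operator and $e_ip_n$ are
bounded. Put $b_n=e_i(p_n'-p_n)$. Letting $f$ increase to $p_n$ in (\ref{Y}), we get
$$E_i\act(\Phi(p_n)Y)=-\Phi(b_n)Y,\qquad E_i^*\act(\Phi(p_n)Y)=\Phi(b_n^*)Y .$$

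We estimate $b_n$. By Lemma 9, $e_i^*p_n$ lies in $F^\infty\cap N$. The invariance of $h$
gives $h(E_i\act(e_i^*p_n))=0$. By (\ref{ee}),
$$E_i\act(e_i^*p_n)=\frac{1-\delta_{i,\tau i}\,a_{-\alpha_i}}{q_i^{-1}-q_i}\,p_n
-q_i^{-2}\,b_n^*b_n .$$
When $\tau i=i$ we have $a_{-\alpha_i}\ge0$, by (\ref{ak}). So $h(b_n^*b_n)$ is bounded in $n$.

The vector functional of an element of $L_c$, restricted to $M$, is dominated by a multiple
of $h$. Hence $\|\Phi(b_n)\eta\|$ is bounded for each $\eta\in H\odot L_c$. Moreover the range
projection of $b_n$ tends strongly to $0$. Since $Y$ commutes with $\Phi(F)$, both
$\Phi(b_n)Y$ and $\Phi(b_n^*)Y$ tend to $0$ as forms on $H\odot L_c$.

Letting $n\to\infty$, we obtain $E_i\act Y=E_i^*\act Y=0$. So $Y$ is invariant under
$\widetilde\U$, and therefore lies in $F\ot1$. It commutes with $\Phi(F)$, whose slices
generate $F$. Thus $Y$ is a scalar, and so is $d$.\qed

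\bigskip
\noindent{\bf References}
\medskip

\noindent[AS] ANDRUSKIEWITSCH N., SCHNEIDER H.-J., {\em A characterization of quantum
groups}, J. reine angew. Math. 577 (2004), 81--104.

\noindent[BK] BALAGOVI\'C M., KOLB S., {\em Universal K-matrix for quantum symmetric pairs},
J. reine angew. Math. 747 (2019), 299--353.

\noindent[BW] BAO H., WANG W., {\em Canonical bases arising from quantum symmetric pairs},
Invent. Math. 213 (2018), 1099--1177.

\noindent[D1] DELORME P., {\em Sur les triples de Manin pour les alg\`ebres de Lie
r\'eductives complexes}, arXiv:math/9912055.

\noindent[D2] DELORME P., {\em Classification des triples de Manin pour les alg\`ebres de Lie
r\'eductives complexes}, J. Algebra 246 (2001), 97--174.

\noindent[DC1] DE COMMER K., {\em Galois objects and cocycle twisting for locally compact
quantum groups}, J. Operator Theory 66 (2011), 59--106.

\noindent[DC2] DE COMMER K., {\em On a correspondence between $SU_q(2)$,
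$\widetilde E_q(2)$ and $\widetilde{SU}_q(1,1)$}, Comm. Math. Phys. 304 (2011), 187--228.

\noindent[DC3] DE COMMER K., {\em Quantisation of semisimple real Lie groups}, preprint, 2024.

\noindent[DM] DE COMMER K., MATASSA M., {\em Quantum flag manifolds, quantum symmetric spaces
and their associated universal K-matrices}, Adv. Math. 366 (2020), 107029.

\noindent[DMo] DE COMMER K., MOORE S. T., {\em Representation theory of the reflection equation
algebra I}, preprint, 2024.

\noindent[Ja] JANTZEN J. C., {\em Darstellungen halbeinfacher algebraischer Gruppen und
zugeordnete kontravariante Formen}, Bonner Math. Schriften 67, 1973.

\noindent[Jo] JOSEPH A., {\em Quantum groups and their primitive ideals}, Springer, 1995.

\noindent[KK] KOELINK E., KUSTERMANS J., {\em A locally compact quantum group analogue of the
normalizer of $SU(1,1)$ in $SL(2,\C)$}, Comm. Math. Phys. 233 (2003), 231--296.

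\noindent[Ko] KOROGODSKY L. I., {\em Quantum group $SU(1,1)\rtimes\mathbb Z_2$ and
``super-tensor'' products}, Comm. Math. Phys. 163 (1994), 433--460.

\noindent[KV] KUSTERMANS J., VAES S., {\em Locally compact quantum groups in the von Neumann
algebraic setting}, Math. Scand. 92 (2003), 68--92.

\noindent[M] MATSUKI T., {\em The orbits of affine symmetric spaces under the action of minimal
parabolic subgroups}, J. Math. Soc. Japan 31 (1979), 331--357.

\noindent[Mo] MONTGOMERY S., {\em Hopf algebras and their actions on rings}, CBMS Regional
Conf. Ser. 82, Amer. Math. Soc., 1993.

\noindent[PW] PODLE\'S P., WORONOWICZ S. L., {\em Quantum deformation of Lorentz group}, Comm.
Math. Phys. 130 (1990), 381--431.

\noindent[Re] RESHETIKHIN N., {\em Multiparameter quantum groups and twisted quasitriangular
Hopf algebras}, Lett. Math. Phys. 20 (1990), 331--335.

\noindent[Sa] SAKAI S., {\em $C^*$-algebras and $W^*$-algebras}, Springer, 1971.

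\noindent[To] TOMATSU R., {\em Product type actions of $G_q$}, Adv. Math. 269 (2015), 162--196.

\noindent[Tw] TWIETMEYER E., {\em Real forms of $U_q(\g)$}, Lett. Math. Phys. 24 (1992), 49--58.

\noindent[VD] VAES S., VAN DAELE A., {\em The Heisenberg commutation relations, commuting squares
and the Haar measure on locally compact quantum groups}, in Operator algebras and mathematical
physics, Theta, Bucharest, 2003, 379--400.

\noindent[VV] VAES S., VAINERMAN L., {\em Extensions of locally compact quantum groups and the
bicrossed product construction}, Adv. Math. 175 (2003), 1--101.

\noindent[W] WORONOWICZ S. L., {\em Unbounded elements affiliated with $C^*$-algebras and
non-compact quantum groups}, Comm. Math. Phys. 136 (1991), 399--432.

\end{document}
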